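\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Holomorphic Lefschetz fibrations with no continuous sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct holomorphic Lefschetz fibrations $\pi: M \to \CP^1$ that have no \emph{continuous} section, although the complement of a regular fiber is simply connected. Thus the vanishing of the Baykur--Hamada obstruction does not guarantee a section, even when $M$ is a projective surface. We also exclude all continuous multisections up to any given degree and genus, and we show that the fundamental group of $M$ can be that of any smooth projective variety. The proof plays a congruence against a Milnor--Wood inequality, which comes from the complex hyperbolic structure on the moduli space of twelve points on the line.
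\end{abstract}
\maketitle

\section{Introduction}

Every projective surface carries Lefschetz pencils, and by work of Donaldson \cite{donaldson} and Gompf \cite[Chapter 10]{gompf-stipsicz} such pencils also characterize the $4$-manifolds that admit symplectic structures. Blowing up the base points of a pencil gives a Lefschetz fibration with sections. A general Lefschetz fibration has no such built-in sections, and a basic problem is to decide when a section exists. A holomorphic fibration may well lack \emph{holomorphic} sections. This paper concerns the much weaker requirement that a continuous section exist. We show that it can fail for holomorphic fibrations whose vanishing cycles kill the whole fundamental group of the fiber.

\subsection{Existence of sections of Lefschetz fibrations}
By the Geometric Mordell theorem of Manin and Grauert \cite{manin,grauert}, a nontrivial holomorphic Lefschetz fibration of genus $g \geq 2$ has finitely many holomorphic sections. Lee and Serv\'an \cite{lee-servan} showed that such a fibration can nevertheless have infinitely many homologically distinct smooth sections. Their construction modifies one given section, and they draw attention to the question of whether a first section always exists. This long-standing question is Problem 2.22 of \cite{K3}. Hillman and Pedrotti \cite{hillman-pedrotti} gave algebraic criteria for continuous and smooth sections, and Baykur and Hamada recently answered the question in the symplectic category.

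\begin{thm}[{Baykur--Hamada \cite[Theorem A]{baykur-hamada}}]
For $g = 7$ and $g = 9$, there are infinitely many symplectic Lefschetz fibrations of genus $g$ over $S^2$ with no smooth section.
\end{thm}

Their obstruction is the class $\omega$ of the meridian of a regular fiber $F$ in the group
\[
	\pi_1(M - F) \cong \pi_1(\Sigma_g)/\langle\!\langle \text{vanishing cycles} \rangle\!\rangle .
\]
A section provides a disk bounded by the meridian, so it forces $\omega = 1$. We show that sections can be absent when this whole group is trivial, and that this happens for projective surfaces.

\begin{thm}\label{thm:main}
There exist a smooth projective surface $M$ and a holomorphic Lefschetz fibration $\pi: M \to \CP^1$ such that
\begin{enumerate}[(a)]
\item the complement of a regular fiber of $\pi$ is simply connected, and
\item $\pi$ admits no continuous section.
\end{enumerate}
\end{thm}

In these examples $M$ is simply connected, the fiber class is primitive, and some smooth map $S^2 \to M$ meets $F$ transversely in exactly one point. In terms of monodromy, the theorem has the following consequence.

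\begin{cor}\label{cor:factorization}
For some $g \geq 2$, a holomorphic Lefschetz fibration has a monodromy factorization $T_{\ell_n} \dots T_{\ell_1} = 1 \in \Mod(\Sigma_g)$ with the following properties. The curves $\ell_i$ normally generate $\pi_1(\Sigma_g)$, and the relation does not lift to a relation among Dehn twists in $\Mod(\Sigma_{g,1})$.
\end{cor}

\subsection{Multisections and base change}
A \emph{multisection of degree $d$ and genus $h$} of $\pi: M \to S^2$ is a continuous map $\sigma: C \to M$, where $C$ is a closed, connected, oriented surface of genus $h$, such that $\pi \circ \sigma$ is an orientation-preserving branched covering of degree $d$. It is the same thing as a continuous section of the pullback of $\pi$ to $C$. We do not ask that $\sigma$ be injective or that it avoid the critical points. Theorem \ref{thm:main} is a special case of the next result.

\begin{thm}\label{thm:multi}
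Let $D \geq 1$ and let $Z$ be a smooth, connected projective variety. There is a holomorphic Lefschetz fibration $\pi: M \to \CP^1$, with regular fiber $F$, such that
\begin{enumerate}[(a)]
\item the natural map $\pi_1(M - F) \to \pi_1(M)$ is an isomorphism, and both groups are isomorphic to $\pi_1(Z)$;
\item $\pi$ has no multisection of degree at most $D$ and genus at most $D$.
\end{enumerate}
\end{thm}

Lee and Serv\'an showed that the untwisted fiber sum of two copies of a nontrivial fibration with a section has infinitely many sections \cite[Corollary 1.4]{lee-servan}. Baykur and Hamada showed that a fibration with primitive fiber class always has a smoothly embedded $2$-section \cite[Theorem B]{baykur-hamada}. The following corollary complements both results.

\begin{cor}\label{cor:sums}
For every $D \geq 2$ there is a holomorphic Lefschetz fibration with simply connected fiber complement such that
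\begin{enumerate}[(a)]
\item no untwisted fiber sum of at most $D$ copies of it has a continuous section, and
\item each of its $2$-sections is connected of genus greater than $D$.
\end{enumerate}
\end{cor}

Our surface $M$ maps to a fixed singular surface $X$, and the singular points of $X$ are hit only by $r$ of the fibers. A section of $\pi$ therefore gives a sphere in $X$ with at most $r$ orbifold points. The orbifold $X$ maps to a ball quotient, so the degree of this sphere is bounded by a Milnor--Wood inequality. On the other hand, we arrange that the degree lies in a prescribed residue class modulo a large prime $p$. The congruence is imposed by a covering of degree $p^2$. The main difficulty is to keep $r$ independent of $p$ while each singular fiber has only one node. The vanishing cycles of the $r$ special fibers are also what kills the fundamental group.

Several ingredients are borrowed. Milnor--Wood type bounds for sections appear in the work of Smith \cite{smith}. The covering is a variant of the one of Bloch and Gieseker \cite{bloch-gieseker}, and the use of divisibility to constrain degrees of curves is in the spirit of Koll\'ar's examples \cite{trento}. The surface $X$ is a triple plane built from curves studied by Zariski \cite{zariski}, and the ball quotient is due to Deligne--Mostow, Mostow and Thurston \cite{deligne-mostow,mostow,thurston}. The special fibers are the usual stable reductions of higher cusps; see \cite{hassett}.

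The genus of our examples is very large and depends on $D$, and the examples have reducible fibers. We do not know whether these features are necessary.

\begin{question}
What is the least genus of a fibration as in Theorem \ref{thm:main}? Can all of its fibers be irreducible?
\end{question}

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation and states a general criterion (Theorem \ref{thm:criterion}). Section \ref{sec:construction} constructs the fibrations. Section \ref{sec:pi1} computes the fundamental group of the complement of a fiber, and Section \ref{sec:obstruction} rules out multisections. In Section \ref{sec:apps} we exhibit a surface to which the criterion applies and deduce the results stated above.

\section{Lefschetz fibrations and singular surfaces}\label{sec:prelim}

In this section we set up the statement of our main tool, which produces a fibration without sections from a singular surface satisfying a Milnor--Wood inequality.

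\subsection{Conventions}
A \emph{holomorphic Lefschetz fibration} is a morphism $\pi: M \to \CP^1$ from a smooth projective surface, with connected fibers and nondegenerate critical points. As in \cite{lee-servan,baykur-hamada}, we require that each fiber contain at most one critical point and no $(-1)$-sphere. We write $t$ for the coordinate on $\C \subseteq \CP^1$.

We use the Lefschetz hyperplane theorem in the following form. No properness is assumed.

\begin{lem}[{Bertini; Goresky--MacPherson \cite[Part II, \S1.2]{GM}}]\label{lem:GM}
Let $V$ be a smooth, connected, quasi-projective variety with a base point free linear system. Suppose that all fibers of the associated map to projective space have dimension at most $\dim V - 3$. Then a general member $W$ is smooth and connected, and $W \hookrightarrow V$ induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$.
\end{lem}

We consider surface singularities of two types, and always use local analytic coordinates $(x,y,w)$ in which they have the equations
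\[
	A_2: \ w^3 = xy, \qquad\qquad D_4: \ w^3 = x^2 + y^3 .
\]
The \emph{central loop} of a $D_4$ point is the free homotopy class, in a punctured neighborhood, of
\[
	\theta \longmapsto (e^{3i\theta}x,\, e^{2i\theta}y,\, e^{2i\theta}w), \qquad 0 \leq \theta \leq 2\pi .
\]
The $D_4$ singularity is the quotient of $\C^2$ by the quaternion group $Q_8$, and $x,y,w$ are invariants of degrees $6,4,4$. The central loop therefore lifts to a path from some $v \in \C^2$ to $-v$. It represents $-1 \in Q_8$ and has order two.

\subsection{Statement of the main theorem}
For a normal projective surface $X$, let $S$ be its singular set and let $X^\circ = X - S$.

\begin{thm}\label{thm:criterion}
Let $X$ be a normal projective surface and $H$ an ample line bundle on $X$. Assume the following.
\begin{itemize}
\item Every point of $S$ is of type $A_2$ or $D_4$.
\item There is a constant $R > 0$ with the following property. If $C$ is a closed, connected, oriented surface of genus $h$, and $\varphi: C \to X$ is a continuous map sending all but at most $m$ points into $X^\circ$, then
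\begin{equation}\label{eqn:MW}
	\lvert \deg \varphi^* H \rvert \leq R \cdot \max(0,\, 2h - 2 + m).
\end{equation}
\end{itemize}
Then for every $D \geq 1$ there is a morphism $\pi: M \to \CP^1$ such that
\begin{enumerate}[(a)]
\item $\pi$ is a holomorphic Lefschetz fibration of genus at least $2$;\label{part:lefschetz}
\item if the central loops of the $D_4$ points normally generate $\pi_1(X^\circ)$, then the complement of a regular fiber of $\pi$ is simply connected;\label{part:pi1}
\item $\pi$ has no multisection of degree at most $D$ and genus at most $D$.\label{part:multi}
\end{enumerate}
\end{thm}

Parts \ref{part:lefschetz}, \ref{part:pi1} and \ref{part:multi} are proved in Sections \ref{sec:construction}, \ref{sec:pi1} and \ref{sec:obstruction} respectively.

\section{Construction of the fibration $\pi: M \to \CP^1$}\label{sec:construction}

We first build a finite cover $Y$ of $X \times \CP^1$. The surface $M$ will be a resolution of a divisor in $Y$.

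\subsection{Choices of constants}\label{sec:constants}
Let $I$ be the ideal sheaf of $S$. Fix a power $A = H^k$ so large that
\begin{enumerate}[(A1)]
\item the restriction $H^0(X, A^j) \to H^0(X, A^j/I^2A^j)$ is onto for all $j \geq 1$, and
\item the sections of $I^2A$ embed $X^\circ$ in a projective space.
\end{enumerate}
Fix a smooth complete curve $C_0 \subseteq X^\circ$ and a trivialization of $A$ near each point of $S$.

For $\xi \in S$, set $n_\xi = 2$ if $\xi$ is of type $D_4$ and $n_\xi = 3$ if $\xi$ is of type $A_2$. Choose pairwise disjoint sets $T_\xi \subseteq \C$ with $\lvert T_\xi \rvert = 6/n_\xi$. Their elements are the \emph{special values}. Let $r$ be the number of special values. So far nothing depends on $D$.

Now choose an integer $a$ and then a prime $p$ with
\begin{equation}\label{eqn:constants}
	a > kR(2 + r)D, \qquad p > (D+1)a, \qquad p > \deg A|_{C_0}.
\end{equation}
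In particular $p$ is odd. Put $q = p^2$.

\subsection{A cover of $X \times \CP^1$}\label{sec:cover}
Let $\cL = A \boxtimes \cO(a)$, and let $\widehat V \to X \times \CP^1$ be the complement of the zero section in $\cL^{-1}$. Sections of $\cL$ are functions on $\widehat V$ that are homogeneous of degree one. Choose general sections
\[
	s_0 \in H^0(\cL), \qquad s_1, s_2 \in H^0(I\cL).
\]
In particular $s_0(\xi, \tau) \neq 0$ for all $\xi \in S$ and $\tau \in T_\xi$. The homogeneous map
\[
	\Phi: \C^3 \to \C^3, \qquad \Phi(u_0,u_1,u_2) = (u_0^p,\ u_1^p - u_0^{p-1}u_2,\ u_2^p)
\]
is finite, because $\Phi^{-1}(0) = \{0\}$. Define
\[
	\widehat Y = \{ (v,u) \in \widehat V \times \C^3 : \Phi(u) = (s_0(v), s_1(v), s_2(v)) \}, \qquad Y = \widehat Y/\C^*,
\]
where $\lambda \cdot (v,u) = (\lambda^p v, \lambda u)$. The variety $Y$ is finite over $X \times \CP^1$, and so it is projective. Monomials of degree $p$ in $u$ are sections of the pullback of $\cL$ to $Y$.

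Let $Y^* \subseteq Y$ be the open set where $u \neq 0$. The group $\C^*$ acts freely over $Y^*$. The associated line bundle $\cL'$ on $Y^*$ satisfies
\begin{equation}\label{eqn:root}
	(\cL')^{p} \cong \cL|_{Y^*}.
\end{equation}
Let $Y^\circ$ be the part of $Y^*$ lying over $X^\circ \times \CP^1$. Over $S \times \CP^1$ the equations force $u_1 = u_2 = 0$, so $Y$ has exactly one point over each point of $S \times \CP^1$.

\begin{lem}\label{lem:Y}
The set $Y - Y^*$ is finite. The threefold $Y^\circ$ is smooth and connected, and the projection $Y^\circ \to \CP^1$ has finitely many critical points.
\end{lem}
\begin{proof}
The set $Y - Y^*$ lies over the common zeros of $s_0,s_1,s_2$. There are finitely many of these in $X^\circ \times \CP^1$ by (A2), and finitely many in $S \times \CP^1$ because $s_0$ does not vanish identically on any line $\{\xi\} \times \CP^1$.

Let $W_0$ be the part of $\widehat V$ over $X^\circ \times \CP^1$. The part of $\widehat Y$ over $X^\circ \times \CP^1$ is the last of three successive hypersurfaces
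\begin{equation}\label{eqn:tower}
\begin{gathered}
	W_1 = \{u_0^p = s_0\} \subseteq W_0 \times \C, \qquad W_2 = \{u_2^p = s_2\} \subseteq W_1 \times \C, \\
	W_3 = \{u_1^p - u_0^{p-1}u_2 = s_1\} \subseteq W_2 \times \C .
\end{gathered}
\end{equation}
Each is a general member of the linear system spanned by the left side of its equation and by all allowed right sides. By (A2) this system is base point free, and a fiber of the associated map lies over a single point of $X^\circ \times \CP^1$. On such a fiber the variables $u_i$ are determined by $v$ up to finitely many choices, so the fiber has dimension at most $1$. The ambient varieties have dimension $5$. By Lemma \ref{lem:GM}, $W_3$ is smooth and connected, and hence so is $Y^\circ$.

It remains to count critical points. Trivialize $\cL$ locally, and let $d_Xs: TX \to \C^3$ be the derivative of $s = (s_0,s_1,s_2)$ along $X$. By Euler's formula, $\Phi(u)$ lies in the image of $d\Phi_u$. Hence a point of $Y^\circ$ is critical exactly when the composition
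\[
	TX \xrightarrow{\ d_Xs\ } \C^3 \longrightarrow \operatorname{coker} d\Phi_u
\]
is not onto. For $u \neq 0$ the corank $j$ of $d\Phi_u$ is at most $2$. Since $\Phi$ is finite, the locus of corank $j$ has codimension at least $j$. So the orbits of pairs $(v,u)$ with corank $j \in \{1,2\}$ form a family of dimension at most $6 - j$. By (A2) the $1$-jet of $s$ at a point of $X^\circ \times \CP^1$ can be prescribed freely. The equations of $\widehat Y$ impose $3$ conditions on this jet, and failure of surjectivity imposes $3 - j$ more. For general $s$, only finitely many points remain.
\end{proof}

\subsection{A divisor in $Y$}\label{sec:divisor}
Let $\mathcal B$ be the span of all products of a section of $I^2A$, a section of $\cO(1)$, and a monomial of degree $p$ in $u$. These are sections of $A^2 \boxtimes \cO(a+1)$ on $Y$. On $Y^\circ$ the equations determine $v$ from $u$ and the image point in $X^\circ \times \CP^1$. So $Y^\circ$ embeds in $X^\circ \times \CP^1 \times \CP^2$, and $\mathcal B$ embeds $Y^\circ$ in a projective space.

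For $\xi \in S$, define the polynomial
\[
	P_\xi(t) = \prod_{\tau \in T_\xi} (t - \tau)^{n_\xi q},
\]
which has degree $6q$. Let $\mathcal S$ be the space of sections of $A^6 \boxtimes \cO(6q)$ on $Y$ spanned by the following two kinds of sections.
\begin{enumerate}[(i)]
\item Products of three elements of $\mathcal B$ and a section of $\cO(6q - 3a - 3)$.
\item Pullbacks of those sections on $X \times \CP^1$ whose expansion along each line $\{\xi\} \times \CP^1$, modulo $I^2$, has the form
\[
	c_\xi P_\xi(t) + f_1(t)\,x + f_2(t)\,y + f_3(t)\,w \qquad (c_\xi \in \C),
\]
with $f_3 = 0$ when $\xi$ is of type $A_2$.
\end{enumerate}
Sections of the first kind lie in the ideal generated by $I^2$. They realize arbitrary $2$-jets at any point of $Y^\circ$, and arbitrary $1$-jets at any two distinct points. By (A1), sections of the second kind realize all expansions of the displayed form.

Let $f \in \mathcal S$ be general, and let $\overline M \subseteq Y$ be its zero set. All the $c_\xi$ are nonzero. So the points of $\overline M$ over $S \times \CP^1$ are exactly those over the pairs $(\xi,\tau)$ with $\tau \in T_\xi$. We call them the \emph{special points}. There is one for each special value, and they lie in $Y^*$. They are the only base points of $\mathcal S$, so $\overline M$ misses the finite set $Y - Y^*$ and the critical points of $Y^\circ \to \CP^1$. Thus $\overline M$ is the union of the special points and
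\[
	M^\circ := \overline M \cap Y^\circ .
\]

\begin{lem}\label{lem:ordinary}
The surface $M^\circ$ is smooth and connected. The critical points of $M^\circ \to \CP^1$ are nondegenerate and have distinct critical values, none of which is special or equal to $\infty$.
\end{lem}
\begin{proof}
The first statement is Lemma \ref{lem:GM}. Near a noncritical point of $Y^\circ \to \CP^1$, choose coordinates $(z_1,z_2,t)$. A critical point on $M^\circ$ satisfies the three conditions $f = \partial_{z_1}f = \partial_{z_2}f = 0$. Degeneracy adds the fourth condition $\det(\partial_{z_i}\partial_{z_j}f) = 0$, and the point moves in a $3$-dimensional family. Two critical points in one fiber impose six conditions, and such pairs form a $5$-dimensional family. A critical point in a prescribed fiber imposes three conditions on a $2$-dimensional family. So a general $f$ avoids all three possibilities.
\end{proof}

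\subsection{The special fibers}\label{sec:special}
The divisor $\overline M$ is tangent to high order to the curves over $S \times \CP^1$. The next proposition shows that the ramification of $Y$ compensates for this exactly, so that a single ordinary node results.

\begin{prop}\label{prop:local}
Each special point of $\overline M$ has a resolution with the following properties.
\begin{enumerate}[(a)]
\item The exceptional set is a smooth curve $E$ of genus $(3q-1)/2$.
\item The projection to $\CP^1$ has exactly one critical point on $E$, and it is nondegenerate.
\item If the special point lies over a $D_4$ point $\xi$, then a meridian of $E$ maps to the central loop of $\xi$.
\end{enumerate}
\end{prop}
\begin{proof}
Translate $t$ so that the special value is $0$. Use the $\C^*$-action to set $u_0 = 1$, and write $u = u_1$. In the coordinates $(x,y,w,t,u,u_2)$, the germ of $\overline M$ is defined by the equation of $X$ together with
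\begin{equation}\label{eqn:three}
	u_2 = u^p - s_1/s_0, \qquad u_2^p = s_2/s_0, \qquad f = 0 .
\end{equation}

\medskip\noindent
\emph{Step 1: Reduction to a hypersurface.} Assign the weights
\[
\begin{array}{c|cccccc}
	\text{variable} & t & u & u_2 & w & x & y \\ \hline
	\text{weight} & 1 & 2 & 2p & 2q & 3q & n_\xi q
\end{array}
\]
The equation of $X$ is homogeneous of weight $6q$. Elements of $I$ have weight at least $2q$, and elements of $I^2$ have weight at least $4q$. So the lowest weight parts of \eqref{eqn:three} are, up to scalars,
\begin{equation}\label{eqn:initial}
	u_2 = u^p, \qquad u_2^p = \ell, \qquad t^{n_\xi q} = \ell' .
\end{equation}
In the $D_4$ case, $\ell$ and $\ell'$ are general linear forms in $y$ and $w$. In the $A_2$ case, $\ell$ is a nonzero multiple of $w$ and $\ell'$ is a general linear form in $x$ and $y$; here we use $f_3 = 0$.

In both cases the Jacobian of \eqref{eqn:three} with respect to $(u_2,y,w)$ is invertible, and \eqref{eqn:initial} can be solved for these three variables. The implicit function theorem therefore expresses $u_2,y,w$ as power series in $x,u,t$, whose lowest weight parts are the solutions of \eqref{eqn:initial}. We substitute them into the equation of $X$.

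In the $D_4$ case the lowest weight part of the result is
\[
	x^2 = w^3 - y^3 = \prod_{i=1}^3 (\alpha_i u^q + \beta_i t^{2q}),
\]
where all $\alpha_i, \beta_i$ are nonzero and no two factors are proportional. In the $A_2$ case it is $\alpha u^{3q} = x(x + \beta t^{3q})$ with $\alpha\beta \neq 0$, and we complete the square in $x$. In either case, after a homogeneous change of the coordinate $x$, the germ of $\overline M$ is
\begin{equation}\label{eqn:germ}
	x^2 = \prod_{i=1}^{3q} (u - \lambda_i t^2) + (\text{terms of weight greater than } 6q),
\end{equation}
with distinct $\lambda_i \in \C$.

\medskip\noindent
\emph{Step 2: The resolution.} Blow up $(x,u,t)$ with weights $(3q,2,1)$. The exceptional curve $E$ is cut out in the weighted projective plane by the lowest weight part of \eqref{eqn:germ}. It does not contain $[1:0:0]$, so two charts cover it.

In the first chart $x = t^{3q}x'$ and $u = t^2u'$, and the strict transform is
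\[
	(x')^2 = \prod_i (u' - \lambda_i) + t(\cdots).
\]
The locus $t = 0$ is a smooth affine hyperelliptic curve of genus $(3q-1)/2$. Along it the surface is smooth and $t$ is a submersion.

In the second chart $u = \eta^2$, $x = \eta^{3q}x''$ and $t = \eta t''$. Since $3q$ is odd, these coordinates are taken modulo the involution $(\eta,x'',t'') \mapsto (-\eta,-x'',-t'')$. The strict transform is
\[
	(x'')^2 = \prod_i \big(1 - \lambda_i (t'')^2\big) + \eta(\cdots).
\]
The points of $E$ outside the first chart have $\eta = t'' = 0$ and $x'' = \pm 1$. The involution exchanges these two solutions, so they give one point of $E$. There the surface is smooth, with local coordinates $(\eta,t'')$ in which $E = \{\eta = 0\}$ and $t = \eta t''$. This proves (a) and (b).

\medskip\noindent
\emph{Step 3: The meridian.} Take a small disk in the first chart that is transverse to $E$ and parametrized by $t$. In the $D_4$ case its image in $X$ is
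\[
	(x,y,w) = (x_0t^{3q} + \cdots,\ y_0t^{2q} + \cdots,\ w_0t^{2q} + \cdots),
\]
where the dots are terms of higher order in $t$. We have $(y_0,w_0) \neq (0,0)$, since $\ell'(y_0,w_0) = 1$. For $0 < \varepsilon \leq 1$, replace $t$ by $\varepsilon t$ and divide the three coordinates by $\varepsilon^{3q}$, $\varepsilon^{2q}$, $\varepsilon^{2q}$. As $\varepsilon \to 0$, this is a homotopy in $\{w^3 = x^2+y^3\} - \{0\}$ from the boundary of the disk to the $q$-th power of the central loop. The central loop has order two and $q$ is odd, so (c) follows.
\end{proof}

Let $M$ be the surface obtained by resolving all special points of $\overline M$ in this way. We call the $r$ exceptional curves \emph{tails}. Let
\[
	\pi: M \to \CP^1, \qquad \psi: M \to X
\]
be the projections. Then $\psi^{-1}(S)$ is the union of the tails, and its complement is $M^\circ$. The fiber $F = \pi^{-1}(\infty)$ is regular.

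\begin{proof}[Proof of Theorem \ref{thm:criterion}\ref{part:lefschetz}]
The surface $M$ is smooth, connected and projective. By Lemma \ref{lem:ordinary} and Proposition \ref{prop:local}, the critical points of $\pi$ are nondegenerate and lie in distinct fibers. In particular all fibers are reduced. The Stein factorization of $\pi$ is thus an unramified cover of $\CP^1$, so the fibers are connected.

Let $C$ be the normalization of a component of a fiber, other than a tail. It maps finitely to $X$, so $H$ has positive degree on it. At most one point of $C$ maps to $S$, and none does if the fiber is regular. By \eqref{eqn:MW}, $C$ has positive genus, and regular fibers have genus at least $2$. Tails have positive genus too, so no fiber contains a sphere.
\end{proof}

\section{The fundamental group of $M - F$}\label{sec:pi1}

Let $\widehat X \to X^\circ$ be the complement of the zero section in $A^{-1}|_{X^\circ}$. Let $\gamma \in \pi_1(\widehat X)$ be the class of a circle in a fiber. It is central, and $\pi_1(\widehat X)/\langle \gamma \rangle = \pi_1(X^\circ)$.

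\begin{lem}\label{lem:pi1}
There is an isomorphism
\[
	\pi_1(M^\circ - F) \cong \pi_1(\widehat X)/\langle \gamma^p \rangle
\]
that is compatible with the maps of both groups to $\pi_1(X^\circ)$.
\end{lem}
\begin{proof}
Throughout the proof, restrict all varieties to $\C \subseteq \CP^1$. Then $W_0 = \widehat X \times \C$. Applying Lemma \ref{lem:GM} to the three hypersurfaces in \eqref{eqn:tower} shows that $W_3 \to \widehat X$ induces an isomorphism on $\pi_1$. The locus $u = 0$ has codimension three in $W_3$, and removing it does not change $\pi_1$. What remains is a principal $\C^*$-bundle over $Y^\circ$. Its fiber circle maps to $\gamma^p$, because $\lambda$ acts on $v$ by $\lambda^p$. So the part of $Y^\circ$ over $\C$ has fundamental group $\pi_1(\widehat X)/\langle \gamma^p \rangle$. One more application of Lemma \ref{lem:GM}, to the linear system $\mathcal S$ on this threefold, finishes the proof.
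\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}\ref{part:pi1}]
The group $G = \pi_1(M - F)$ is the quotient of $\pi_1(M^\circ - F)$ by the normal closure of the meridians of the tails. By Lemma \ref{lem:pi1} and Proposition \ref{prop:local}(c), $G/\langle \gamma \rangle$ is a quotient of $\pi_1(X^\circ)$ in which every central loop is trivial. By hypothesis $G/\langle \gamma \rangle = 1$. So $G$ is cyclic and generated by $\gamma$, and $\gamma^p = 1$.

Being abelian, $G$ is a quotient of $H_1(\widehat X;\Z)$. Restricting the bundle $\widehat X$ to the curve $C_0$ shows that the class of $\gamma$ in $H_1(\widehat X;\Z)$ is killed by $\deg A|_{C_0}$. This integer is positive and smaller than the prime $p$. Hence $G = 1$.
\end{proof}

\section{The obstruction to multisections}\label{sec:obstruction}

We now compare \eqref{eqn:root} with \eqref{eqn:MW}.

\begin{proof}[Proof of Theorem \ref{thm:criterion}\ref{part:multi}]
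Suppose that $\sigma: C \to M$ is a multisection of degree $d \leq D$ and genus $h \leq D$. Put
\[
	N = \deg (\psi \circ \sigma)^* A \in \Z .
\]
The map $M \to Y$ has image in $Y^*$. So by \eqref{eqn:root}, the line bundle $\psi^*A \otimes \pi^*\cO(a)$ is a $p$-th power on $M$. Taking degrees along $\sigma$ gives
\[
	N + ad \equiv 0 \pmod p .
\]
By \eqref{eqn:constants} we have $a \leq ad \leq p - a$. Therefore $\lvert N \rvert \geq a$.

On the other hand, $\psi^{-1}(S)$ is contained in the fibers over the $r$ special values. At most $rd$ points of $C$ lie over these values, so at most $rd$ points of $C$ map to $S$. Since $A = H^k$, the inequality \eqref{eqn:MW} gives
\[
	\lvert N \rvert \leq kR(2h + rd) \leq kR(2 + r)D < a .
\]
This is a contradiction.
\end{proof}

\begin{rmk}
The fibration does have spheres of degree one over the base when $M - F$ is simply connected. The proof shows that each of them meets the tails in many points. A section would have to meet each tail at most once.
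\end{rmk}

\section{Proof of Theorem \ref{thm:main} and other applications of Theorem \ref{thm:criterion}}\label{sec:apps}

We need a surface $X$ with two competing properties. Its smooth locus must have a fundamental group large enough to force \eqref{eqn:MW}, and this group must be normally generated by the central loops.

\subsection{A triple plane}\label{sec:triple}
Regard $\CP^{12}$ as the space of binary forms of degree $12$. The discriminant is a hypersurface of degree $22$, and its complement is the configuration space of $12$ unordered points on the sphere. Let $P \subseteq \CP^{12}$ be a general plane, and let $\Delta \subseteq P$ be its intersection with the discriminant. The singular points of $\Delta$ are nodes, at forms with two double roots, and ordinary cusps, at forms with a triple root. No form in $P$ has a root of multiplicity greater than three.

The group $\pi_1(P - \Delta)$ is the spherical braid group $B_{12}(S^2)$; see \cite{zariski}, or apply Lemma \ref{lem:GM}. Its standard generators $b_1, \dots, b_{11}$ are meridians of $\Delta$, and they satisfy
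\begin{equation}\label{eqn:sphere}
	b_1 \cdots b_{11} b_{11} \cdots b_1 = 1 .
\end{equation}

Let $Q \subseteq P$ be a general conic. The curve $\Delta \cup Q$ has degree $24$, so there is a cyclic triple cover
\[
	X \to P
\]
branched along it. Let $H$ be the pullback of $\cO_P(1)$, which is ample. The surface $X$ has a $D_4$ point over each cusp of $\Delta$ and an $A_2$ point over each node of $\Delta \cup Q$, and it is smooth elsewhere.

Near a cusp, $P$ is the versal deformation space of the triple root. Rotating the three nearby roots once about their center acts on the two coefficients of the cubic with weights $3$ and $2$. Thus the central loop of a $D_4$ point projects to the full twist on three strands, which is conjugate to $(b_1b_2)^3$.

\begin{lem}\label{lem:generate}
The central loops of the $D_4$ points normally generate $\pi_1(X^\circ)$.
\end{lem}
\begin{proof}
We first show that $B_{12}(S^2)$ becomes trivial on imposing $b_1^3 = (b_1b_2)^3 = 1$. By conjugation, $b_i^3 = 1$ for all $i$ and $(b_3b_2)^3 = 1$. For $i \in \{1,3\}$ the braid relation gives $(b_ib_2)^3 = b_i^2b_2b_i^2b_2$. Hence
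\[
	(b_i^{-1}b_2)^2 = 1, \qquad \text{and so} \qquad b_2b_i^{-1}b_2^{-1} = b_ib_2^{-2} = b_ib_2 .
\]
Since $b_1$ and $b_3$ commute, so do $b_1b_2$ and $b_3b_2$. This says that $b_1b_2b_3 = b_3b_2b_1$. Therefore $z = b_1b_3^{-1}$ commutes with $b_2$, as well as with $b_1$ and $b_3$. Now
\[
	1 = (b_1^{-1}b_2)^2 = z^{-2}(b_3^{-1}b_2)^2 = z^{-2},
\]
while $z^3 = 1$. So $b_1 = b_3$. Then $b_4$ commutes with $b_3$, and the braid relation gives $b_3 = b_4$. By conjugation all the $b_i$ are equal. The quotient is thus cyclic, and its order divides both $3$ and, by \eqref{eqn:sphere}, $22$. So it is trivial.

Let $\Gamma$ be the quotient of $\pi_1(P - (\Delta \cup Q))$ by the normal closure of the cubes of all meridians. Then $\pi_1(X^\circ)$ is the kernel of the surjection $\Gamma \to \Z/3\Z$ that defines the cover. Let $K$ be the normal closure in $\pi_1(X^\circ)$ of the central loops. The deck group of $X \to P$ fixes each $D_4$ point and preserves its central loop, so $K$ is normal in $\Gamma$.

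By Oka and Sakamoto \cite{oka-sakamoto}, if two affine plane curves of degrees $d_1,d_2$ meet in $d_1d_2$ distinct points, then the fundamental group of the complement of their union is the product of the groups of their complements. Applied with a general line at infinity, this shows that the meridian $\mu$ of $Q$ is central in $\Gamma$. The quotient of $\Gamma/K$ by $\mu$ is the quotient of $B_{12}(S^2)$ considered above, which is trivial. So $\Gamma/K$ is generated by $\mu$ and has order $3$. It follows that $K = \pi_1(X^\circ)$.
\end{proof}

\subsection{The Milnor--Wood inequality}\label{sec:MW}
We use two known results. A binary form of degree $12$ is \emph{stable} if all its roots have multiplicity less than six. Let $\B^9$ be the unit ball in $\C^9$.

\begin{thm}[{Deligne--Mostow, Mostow, Thurston \cite{deligne-mostow,mostow,thurston}}]\label{thm:DM}
There is an arithmetic lattice $\Lambda < \PU(1,9)$ and an analytic isomorphism from the quotient of the space of stable forms by $\PGL_2(\C)$ onto $\B^9/\Lambda$. On the complement of the discriminant, the resulting map to $\B^9/\Lambda$ lifts to a holomorphic map from the universal cover to $\B^9$. This lift is equivariant for a homomorphism $B_{12}(S^2) \to \Lambda$ that sends each $b_i$ to an element of order three.
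\end{thm}

\begin{thm}[{Toledo \cite{toledo}}]\label{thm:toledo}
Let $U$ be a quotient of $\B^9$ by a torsion-free discrete group, with canonical bundle $K_U$. There is a constant $c$ such that every continuous map $\varphi$ from a closed, connected, oriented surface $C$ to $U$ satisfies $\lvert \deg \varphi^*K_U \rvert \leq c \cdot \max(0, -\chi(C))$.
\end{thm}

\begin{lem}\label{lem:MW}
The pair $(X,H)$ satisfies \eqref{eqn:MW} for some $R > 0$.
\end{lem}
\begin{proof}
All forms in $P$ are stable, so Theorem \ref{thm:DM} gives a holomorphic map $P \to \B^9/\Lambda$. It is not constant, as $P$ contains forms both with and without multiple roots. The monodromy homomorphism kills $\mu$ and the cubes of the $b_i$, so it induces a homomorphism $\pi_1(X^\circ) \to \Lambda$.

Choose a torsion-free normal subgroup $\Lambda' < \Lambda$ of finite index, and let $U = \B^9/\Lambda'$. Let $X' \to X$ be the finite normal cover, unramified over $X^\circ$, that corresponds to the preimage of $\Lambda'$. Away from $\Delta \cup Q$, the map $X' \to \B^9/\Lambda$ lifts to $U$. Since $X'$ is normal and $U \to \B^9/\Lambda$ is finite, the lift extends to a holomorphic map $\rho: X' \to U$.

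A positive power of $K_U$ descends to an ample line bundle on $\B^9/\Lambda$ \cite{baily-borel}. Its pullback to the plane $P$ is a positive power of $\cO_P(1)$. So in $H^2(X';\mathbb Q)$, the pullback of $c_1(H)$ equals $\kappa\, \rho^*c_1(K_U)$ for some $\kappa > 0$.

Now let $\varphi: C \to X$ send the complement of $m$ points into $X^\circ$. Pull back $X' \to X$ to this complement, take a connected component, and fill in its punctures. This gives a branched cover $C' \to C$, of some degree $n$, with
\[
	-\chi(C') \leq n(2h - 2 + m).
\]
The lift of $\varphi$ extends continuously over the punctures, because $X' \to X$ is finite. Theorem \ref{thm:toledo}, applied to $C' \to X' \to U$, gives
\[
	n\, \lvert \deg \varphi^*H \rvert \leq \kappa c \cdot n \max(0,\, 2h - 2 + m).
\]
So we may take $R = \kappa c$.
\end{proof}

\subsection{Proofs of the results in the introduction}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:factorization} and \ref{cor:sums}]
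By Lemmas \ref{lem:generate} and \ref{lem:MW}, Theorem \ref{thm:criterion} applies to the triple plane $X$. For each $D$ it gives a holomorphic Lefschetz fibration with simply connected fiber complement and with no multisection of degree and genus at most $D$. A continuous section is a multisection of degree $1$ and genus $0$. This proves Theorem \ref{thm:main}.

The group $\pi_1(M - F)$ is the quotient of $\pi_1(\Sigma_g)$ by the normal closure of the vanishing cycles. A lift of the monodromy factorization to Dehn twists in $\Mod(\Sigma_{g,1})$ would define a smooth section. Corollary \ref{cor:factorization} follows.

The untwisted fiber sum of $d$ copies of $\pi$ is the pullback of $\pi$ by a cyclic cover $S^2 \to S^2$ of degree $d$, branched at two nearby regular values. A section of it is a multisection of $\pi$ of degree $d$ and genus $0$. A disconnected $2$-section is a pair of sections, and a connected one is a multisection of degree $2$. This proves Corollary \ref{cor:sums}.
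\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
Let $X_Z \subseteq X \times Z$ be the intersection of $\dim Z$ general members of a sufficiently ample linear system. The projection $X_Z \to X$ is finite and is \'etale over $S$, and $X_Z$ is smooth over $X^\circ$. So $X_Z$ has only $A_2$ and $D_4$ points, and the pullback of $H$ is ample. Composing with $X_Z \to X$ shows that \eqref{eqn:MW} holds for $X_Z$. Apply Theorem \ref{thm:criterion} to $X_Z$. This gives a holomorphic Lefschetz fibration $\pi: M \to \CP^1$ satisfying (b), together with a morphism $M \to X_Z \to Z$.

By Lemma \ref{lem:GM}, the inclusion $X_Z^\circ \to X^\circ \times Z$ is an isomorphism on $\pi_1$ and a surjection on $\pi_2$. The bundle $A$ used in the construction is pulled back from $X$. Comparing the homotopy sequences of the associated $\C^*$-bundles gives $\pi_1(\widehat X_Z) \cong \pi_1(\widehat X) \times \pi_1(Z)$. By Lemma \ref{lem:pi1},
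\[
	\pi_1(M^\circ - F) \cong \big( \pi_1(\widehat X)/\langle \gamma^p \rangle \big) \times \pi_1(Z).
\]
The meridians of the tails are null-homotopic in $M$, and hence in $Z$, so they lie in the first factor. Their images in $\pi_1(X^\circ)$ include the central loops of all $D_4$ points of $X$. By Lemma \ref{lem:generate} and the argument of Section \ref{sec:pi1}, they normally generate the first factor. Thus the composition
\[
	\pi_1(M - F) \to \pi_1(M) \to \pi_1(Z)
\]
is an isomorphism. The first map is onto, so both maps are isomorphisms. This proves (a).
\end{proof}

\end{document}
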